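\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\dP}{\mathbb P}
\newcommand{\dS}{\mathbb S}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sN}{\mathsf N}
\newcommand{\iC}{\mathrm i}
\newcommand{\T}{\intercal}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\title{Bulk eigenvalues of perturbed banded Toeplitz matrices:\\ from a lattice to the Ginibre process}
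\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adding a matrix with iid entries of small variance $\sigma_n^2/n$ to a banded Toeplitz matrix of size $n$ moves most of its eigenvalues to the curve drawn by the symbol. The few eigenvalues which stay away from this curve have a known limit. We determine the microscopic limit of the others, and find a transition at $\sigma_n\asymp n^{-1/2}$. Below this level, the eigenvalues form a randomly shifted one-dimensional lattice. Above it, they fill a thin strip and converge to the Ginibre point process, however slowly $\sqrt n\,\sigma_n$ diverges. At the transition they converge to a new point process, the zero set of a Fredholm determinant built from the Volterra operator and a white noise. This process degenerates to the lattice, to the Ginibre process and to the zeroes of a Gaussian analytic function in three different limits. The lattice and critical regimes need only a finite variance. The Ginibre regime is obtained for complex noise with finite moments, from a universality theorem whose hypotheses do not involve the dimension.
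\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Small random perturbations of Toeplitz matrices}

Fix a non-constant Laurent polynomial $\bfa(\lambda)=\sum_{k=-r}^s a_k\lambda^k$ and let $T_n(\bfa)=(a_{j-i})_{1\le i,j\le n}$. We study
\begin{equation}\label{eq:model}
M_n=T_n(\bfa)+\sigma_n\frac{X_n}{\sqrt n},\qquad \sigma_n\to0,\qquad \frac1n\ln\sigma_n\to0,
\end{equation}
where $X_n$ has iid entries. This is the regime called $\sigma=0$ by Bordenave, Capitaine and Chapon \cite{BCC}. It is the basic model for the effect of small errors on the spectrum of a non-normal matrix; see \cite{Bas} for a survey.

Two features of the spectrum of $M_n$ are well understood. First, for polynomially small $\sigma_n$, the empirical spectral measure converges to the image under $\bfa$ of the uniform law on the unit circle $\dS^1$ \cite{BPZ,SV}. Quantitative versions are in \cite{DH,SV,OW}. Second, the outliers, that is the eigenvalues at a fixed distance from $\bfa(\dS^1)$, converge to the zeroes of a random analytic function \cite{BZ,BCC}.

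A compact set disjoint from the curve contains only $O(1)$ eigenvalues. This paper is about the point process formed by the eigenvalues along the curve. To our knowledge its limit has not been identified before, even for a Jordan block with Gaussian noise. In contrast with the outlier process, it depends on the rate at which $\sigma_n$ vanishes.

\subsection{Assumptions on the noise}

We always assume that $X_n$ is the $n\times n$ corner of an array satisfying:
\begin{enumerate}
\item[$(H_0)$] the variables $(X_{ij})_{i,j\ge1}$ are iid and complex, with $\E X_{ij}=0$ and $\E|X_{ij}|^2=1$.
\end{enumerate}
We set $\varrho=\E X_{ij}^2$. In the Ginibre regime we will also need:
\begin{enumerate}
\item[$(H_\infty)$] all moments of $X_{ij}$ are finite, and $|\varrho|<1$.
\end{enumerate}
The condition $|\varrho|<1$ says that the law is not carried by a line. No symmetry and no density is required.

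\subsection{Local coordinate and limit objects}

Fix $\lambda_*\in\dS^1$ which is \emph{regular}: $\bfa'(\lambda_*)\ne0$, and $\bfa$ takes the value $\bfa(\lambda_*)$ at no other point of $\dS^1$. Unless the curve runs more than once through some arc, all but finitely many points are regular. For $\mu$ close to $\lambda_*$ we can write
\begin{equation}\label{eq:factor}
\bfa(\lambda)-\bfa(\mu)=\lambda^d(\lambda-\mu)\bfb_\mu(\lambda),
\end{equation}
where $d$ is an integer and the Laurent polynomial $\bfb_\mu$ has no zero on $\dS^1$ and winding number $0$. The winding numbers of $\bfa$ on the two sides of the curve are $d$ and $d+1$. Transposing $M_n$ replaces $\bfa(\lambda)$ by $\bfa(1/\lambda)$ and $d$ by $-d-1$, so we assume that $d\ge0$. For the Jordan block $\bfa(\lambda)=\lambda$ we have $d=0$.

Let $\cZ_n$ be the point process of the zeroes, counted with multiplicity, of
\[
\zeta\mapsto\det\big(M_n-\bfa(\lambda_*e^{-\zeta/n})\big).
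\]
This is the spectrum near $\bfa(\lambda_*)$, magnified by a factor of order $n$. The symbol curve has become the imaginary axis. The relevant measure of the noise is
\[
\tau_n=\frac{\sqrt n\,\sigma_n}{|\bfa'(\lambda_*)|}.
\]

\paragraph{The limiting noise.} Lemma \ref{le:red} constructs two isometries $\phi^\infty,\psi^\infty:\C^d\to\ell^2(\N)$ which depend only on $\bfa$ and $\lambda_*$. They describe the modes of $T_n(\bfa)-\bfa(\lambda_*)$ localized at the two ends of $\{1,\ldots,n\}$. Define the $d\times d$ matrix
\[
\Xi_{pq}=\sum_{i,j}\overline{\psi^\infty_{ip}}\,X_{ij}\,\phi^\infty_{jq}.
\]
Let $W$ be the infinite matrix whose top left corner is $\Xi$ and whose other entries are independent standard complex Gaussian variables, independent of $\Xi$. Let $W_N$ be its corner of size $d+N$. If $d=0$, or if $X_{11}$ is standard complex Gaussian, all entries of $W$ are iid Gaussian. An empty determinant is equal to $1$.

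\paragraph{The critical process.} For a Hilbert--Schmidt operator $K$ on $\ell^2(\N)$, with $N\times N$ corner $K_N$, the limit
\begin{equation}\label{eq:defF}
\cF(K)=\lim_{N\to\infty}\det\big(0_d\oplus I_N+W_N(I_d\oplus K_N)\big)
\end{equation}
exists in $L^2(\dP)$, see Subsection \ref{subsec:F}. We identify $\ell^2(\N)$ with $L^2[0,1]$ through an enumeration $(e_p)$ of the Fourier basis, and we introduce the Volterra operator
\[
(V_\zeta f)(x)=\int_x^1e^{\zeta(y-x)}f(y)\,dy .
\]
For $\tau>0$, we denote by $\cZ(\tau)$ the zero process of the random entire function $\zeta\mapsto\cF(\tau V_\zeta)$. When $d=0$ this function is $\det(I+\tau WV_\zeta)$. Formally, $\cZ(\tau)$ is then the spectrum of $-\frac{d}{dx}+\tau W$ on $[0,1]$ with the boundary condition $f(1)=0$, where $W$ is the integral operator whose kernel is a complex white noise on $[0,1]^2$.

\paragraph{The lattice and the Ginibre process.} When $\det\Xi\neq0$ almost surely, we set
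\[
\cZ(0)=\ln\Big(-\frac{\det W_0}{\det W_1}\Big)+2\iC\pi\mathbb Z .
\]
For small $\tau$, let $L(\tau)$ be the solution $L>1$ of $\tau e^L=2L$. The Ginibre process is the determinantal process on $\C$ with kernel $\pi^{-1}e^{w\bar w'-|w|^2/2-|w'|^2/2}$.

\subsection{The three regimes}

Convergence of point processes is in law, for the vague topology. Here is the main result.

\begin{thm}\label{th:main}
Let $M_n$ be as in \eqref{eq:model} and let $\lambda_*$ be regular. In \textup{(i)} and \textup{(ii)}, assume that $\lambda_*\ne\pm1$ if $\varrho\ne0$, and that the law of $X_{11}$ has no atom if $d\ge1$.
\begin{enumerate}
\item[\textup{(i)}] If $\tau_n\to0$, then $\cZ_n-L(\tau_n)$ converges to the lattice $\cZ(0)$.
\item[\textup{(ii)}] If $\tau_n\to\tau\in(0,\infty)$, then $\cZ_n$ converges to $\cZ(\tau)$.
\item[\textup{(iii)}] If $\tau_n\to\infty$ and $(H_\infty)$ holds, then for every $x\in(-1,1)$,
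\[
\frac{\cZ_n-x\tau_n^2/2}{\sqrt2\,\tau_n}
\]
converges to the Ginibre process.
\end{enumerate}
\end{thm}

Every sequence $(\sigma_n)$ in \eqref{eq:model} falls, along a subsequence, into one of the three cases. For a noise $n^{-\gamma}X_n$ they are $\gamma>1$, $\gamma=1$ and $1/2<\gamma<1$. The lattice regime is thus the one in which Basak, Vogel and Zeitouni \cite{BVZ} proved localization of the eigenvectors. In the original variable, (iii) describes a strip of width $\sigma_n^2/|\bfa'(\lambda_*)|$ around the curve. The density in this strip is $n/(2\pi\sigma_n^2)$, whatever the symbol.

The critical process contains the two other regimes, and it also contains the outliers.

\begin{thm}\label{th:crit}
Assume that $d=0$, or that $X_{11}$ is standard complex Gaussian.
\begin{enumerate}
\item[\textup{(a)}] The law of $\cZ(\tau)$ is invariant under vertical translations.
\item[\textup{(b)}] As $\tau\to0$, $\cZ(\tau)-L(\tau)$ converges to $\cZ(0)$.
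\item[\textup{(c)}] As $\tau\to\infty$, $(\cZ(\tau)-x\tau^2/2)/(\sqrt2\tau)$ converges to the Ginibre process, for every $x\in(-1,1)$.
\item[\textup{(d)}] For fixed $\tau$ and $L\to\infty$, $\cZ(\tau)/L$ converges on $\{\Re\zeta>0\}$ to the zeroes of
\[
\det\begin{pmatrix}\Xi&\mathbf g(\zeta)\\ \tilde{\mathbf g}(\zeta)^\T&g(\zeta)\end{pmatrix}.
\]
Here $g$ and the $2d$ coordinates of $\mathbf g,\tilde{\mathbf g}$ are independent Gaussian analytic functions, independent of $\Xi$, with kernels $(\zeta+\bar\zeta')^{-2}$ and $(\zeta+\bar\zeta')^{-1}$ respectively.
\end{enumerate}
\end{thm}

For the Jordan block with Gaussian noise, the outliers are the zeroes of the Gaussian analytic function with kernel $(1-z\bar z')^{-2}$ \cite{BZ,BCC}. The function $g$ in (d) is its scaling limit at the unit circle.

\paragraph{Universality without reference to the dimension.} Only about $\tau_n^2$ singular directions of $T_n(\bfa)-z$ are strongly mixed by the noise, and in (iii) this number may be far smaller than $\ln n$. Estimates which lose a power of $n$, or of $\ln n$, are therefore of no use. For a square matrix $A$ and $y>0$, set
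\[
H_A(y)=(A^*A+y^2)^{-1},\qquad \tilde H_A(y)=(AA^*+y^2)^{-1}.
\]
If $\eta>0$ solves $\Tr H_A(\eta)=1$, we write $H=H_A(\eta)$, $\tilde H=\tilde H_A(\eta)$ and
\begin{equation}\label{eq:param}
\alpha=\eta^2\Tr H\tilde H,\qquad \beta=\eta^2\Tr H^2,\qquad \gamma=\eta\Tr H^2A^*,\qquad \ell^{-2}=\alpha+\frac{|\gamma|^2}{\beta}.
\end{equation}
The traces are not normalized, and neither is the noise in the next statement.

\begin{thm}\label{th:univ}
Assume $(H_\infty)$. Let $A_n\in M_n(\C)$ be deterministic matrices for which $\eta$ exists, $\eta\to\infty$, $\liminf\beta>0$ and $\ell$ is bounded. Then the eigenvalue process of $(A_n+X_n)/\ell$ converges to the Ginibre process.
\end{thm}

\subsection{Overview of the proofs}

\paragraph{Step 1: continuity of random determinants.} The map $(Y,S)\mapsto\det(Y+X_nS)\in L^2(\dP)$ is locally Lipschitz for the trace norm in $Y$ and the Hilbert--Schmidt norm in $S$, uniformly in $n$. The Hilbert--Schmidt norm is essential, since $V_\zeta$ is not trace class.

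\paragraph{Step 2: reduction to a Jordan block.} In this topology, $T_n(\bfa)-\bfa(\mu)$ is equivalent to a single Jordan block together with $d$ zero modes. The suitably normalized resolvent of the block converges to $\tau V_\zeta$ in case (ii), and to a rank one operator in case (i). A finite dimensional central limit theorem then gives (i) and (ii).

\paragraph{Step 3: Gaussian noise.} We prove Theorem \ref{th:univ} for Gaussian entries by the partial Schur decomposition method of Maltsev and Osman \cite{MO}, with all errors expressed in terms of $\eta$.

\paragraph{Step 4: general noise.} We compare $X_n$ with a matrix which has a Gaussian component of variance $\eta^{-1/20}$. The comparison is governed by the diagonal entries of the \emph{modulus} of the Hermitized resolvent. These entries control their own derivatives, and the sum of their squares is at most a small power of $\eta$. Inserting this sum in a cutoff removes the need for a local law or a least singular value bound for $A_n+X_n$.

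\paragraph{Comparison with other methods.} The orthogonality of minors behind Step 1 was used for outliers in \cite{BZ,BCG}. In \cite{BC,BCC} the outliers are the zeroes of a determinant of fixed size. Such a reduction also underlies the local statistics of one-dimensional pseudodifferential operators in \cite{NV}. The limit in (ii) is instead a determinant of infinite size.

Bulk universality for iid matrices is due to Tao and Vu \cite{TV} under a four moment condition, and to \cite{MO,Osm} in general. For deformed Ginibre matrices with noise of order one, see \cite{ASS,Zha}. These results do not apply to \eqref{eq:model}: for instance, \cite{MO} assumes a bounded two-dimensional density, while our limiting measure is carried by a curve. Step 4 borrows the moment matching of \cite{TV}, the interpolation of \cite{KY}, the random characteristics of \cite{vSW} and a small ball argument of \cite{SST}. Theorem \ref{th:main} is a non-Hermitian counterpart of the transition for critical random Schr\"odinger operators \cite{KVV}. A different transition, from Poisson to Ginibre statistics, was recently obtained for Gaussian band matrices \cite{Han}.

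\paragraph{Some perspectives.} Real noise is covered by (i) and (ii), but not by (iii). We do not treat the edges $x=\pm1$ of the strip, the points which are not regular, or exponentially small noise. It would also be good to have the correlation functions of $\cZ(\tau)$ in closed form.

\paragraph{Organization of the paper.} Section \ref{sec:prelim} contains Step 1. Parts (i) and (ii) of Theorem \ref{th:main} are proved in Section \ref{sec:weak}. Sections \ref{sec:gauss} and \ref{sec:univ} prove Theorem \ref{th:univ}. Part (iii) and Theorem \ref{th:crit} are deduced in Section \ref{sec:strong}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and two classical facts}

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. Constants $c,C>0$ do not depend on $n$. We use the following facts.
\begin{enumerate}
\item[(F1)] If a Laurent polynomial $\mathbf c$ has no zero on $\dS^1$ and winding number $0$, then $\|T_n(\mathbf c)^{-1}\|$ is bounded for large $n$, and $T_n(\mathbf c)^{-1}$ converges strongly on $\ell^2(\N)$ \cite[Chapter 3]{BG}. By a Neumann series, the same holds for $T_n(\mathbf c_n)^{-1}$ if $\mathbf c_n\to\mathbf c$ uniformly on $\dS^1$.
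\item[(F2)] Let $f_n$ be random analytic functions on a domain, with $\E|f_n|^2$ locally uniformly bounded. If their finite dimensional laws converge to those of a random analytic function $f$, and $f\not\equiv0$ a.s., then the zero processes converge \cite[Section 2]{Shi}.
\end{enumerate}

\subsection{Continuity of random determinants}

\begin{lem}\label{le:lip}
For every $N$ there is a constant $C_N$ with the following property, in any dimension. Let $X$ have independent centered entries of variance $1$. Let $\|Y\|\le1$, and let $S$ be within Hilbert--Schmidt distance $1/4$ of a matrix whose rank and norm are at most $N$. Then $\|\det(Y+XS)\|_{L^2}\le C_N$ and, if $\varepsilon=\|Y'\|_1+\|S'\|_2\le1/4$,
\[
\big\|\det(Y+Y'+X(S+S'))-\det(Y+XS)\big\|_{L^2}\le C_N\varepsilon .
\]
\end{lem}

\begin{proof}
The minors of $X$ are orthogonal in $L^2$, and a minor of order $k$ has squared norm $k!=\int_0^\infty p^ke^{-p}dp$. Hence $\E|\det(B+X)|^2=\int_0^\infty e^{-p}\det(B^*B+p)\,dp$. Taking $B=YS^{-1}$ and using continuity in $S$, we get for all $Y,S$
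\begin{equation}\label{eq:second}
\E|\det(Y+XS)|^2=\int_0^\infty e^{-p}\det(Y^*Y+pS^*S)\,dp .
\end{equation}
Let $u\in\C$ with $|u|\le1/(4\varepsilon)$. Then $(Y+uY')^*(Y+uY')\le I+E$ for some $E\ge0$ with $\Tr E\le1$. Also $S+uS'=S_0+S_1$, where $S_0$ has rank and norm at most $N$ and $\|S_1\|_2\le1/2$. For this pair of matrices, the determinant in the integral \eqref{eq:second} is at most
\[
\det(I+E+2pS_0^*S_0+2pS_1^*S_1)\le e^{1+p/2}(1+2pN^2)^N .
\]
So the $L^2$-valued polynomial $u\mapsto\det(Y+uY'+X(S+uS'))$ is bounded on the disc $|u|\le1/(4\varepsilon)$ by a constant depending only on $N$. The Schwarz lemma concludes the proof.
\end{proof}

\subsection{The functional $\cF$}\label{subsec:F}

By the Cauchy--Binet formula, the orthogonality of minors persists when $X$ is replaced by $U^*XU'$ with $U,U'$ isometries. Lemma \ref{le:lip} thus holds for these matrices and, by Fatou's lemma, for their limits in law. The matrix $W_N$ is such a limit: border $X$ by Gaussian rows and columns, and approximate $\phi^\infty,\psi^\infty$ by finitely supported isometries.

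It follows that \eqref{eq:defF} converges in $L^2$, uniformly for $K$ in a compact set of Hilbert--Schmidt operators, and that $\cF$ obeys the bounds of Lemma \ref{le:lip}. In particular $\cF(\tau V_\zeta)$ defines a random entire function.

Let $Z$ be a matrix of size $d+m$, let $u,u':\C^N\to\C^m$ be isometries and let $\kappa\in M_N(\C)$. Then
\begin{equation}\label{eq:finite}
\det\big(0_d\oplus I_m+Z(I_d\oplus u\kappa u'^*)\big)=\det\big(0_d\oplus I_N+(I_d\oplus u')^*Z(I_d\oplus u)(I_d\oplus\kappa)\big),
\end{equation}
because the first matrix is block triangular in a basis which completes the columns of $u'$. By continuity, $\cF(u\kappa u'^*)$ is given by the right-hand side with $Z=W$, for all isometries $u,u':\C^N\to\ell^2(\N)$.

\section{Weak and critical noise}\label{sec:weak}

In this section we are in case (i) or (ii) of Theorem \ref{th:main}. Set $L=L(\tau_n)$ in case (i) and $L=0$ in case (ii), and put
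\[
\delta=\sigma_n/\sqrt n,\qquad m=n-d,\qquad \mu=\lambda_*e^{-(L+\zeta)/n}.
\]
Then $n\delta$ is bounded. By \eqref{eq:model} we have $L=o(n)$, so that $\mu\to\lambda_*$ and $|\bfb_\mu(\mu)|\to|\bfa'(\lambda_*)|$. All estimates are locally uniform in $\zeta$, and an index $0$ denotes the value at $\zeta=0$. For matrices, $o(1)$ refers to $\|\cdot\|_2$ unless stated otherwise.

\subsection{The resolvent of a Jordan block}

Let $\sN=T_m(\lambda)$ be the nilpotent shift, and set
\[
R=(\sN-\mu)^{-1}=\big(-\mu^{i-j-1}\1_{i\le j}\big)_{i,j},\qquad K(\zeta)=\frac{\delta R}{\bfb_\mu(\mu)}.
\]
We say that a sequence of isometries $u:\C^N\to\C^m$, with $N$ fixed, is \emph{spread} if its entries tend to $0$ uniformly and $\varrho\,u^\T u\to0$.

\begin{lem}\label{le:K}
The norms of the rows and columns of $K(\zeta)$ tend to $0$ uniformly. In case (i) there are spread unit vectors $u,u'$ with $K(\zeta)=e^\zeta uu'^*+o(1)$. In case (ii), for every $N$ there are spread isometries $u,u'$ with
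\[
\lim_n\|K(\zeta)-u(\tau V_\zeta)_Nu'^*\|_2=\tau\|V_\zeta-(V_\zeta)_N\|_2 .
\]
In both cases $u$ and $u'$ do not depend on $\zeta$.
\end{lem}

\begin{proof}
In case (ii) there is a constant $\omega\in\dS^1$ such that
\[
K(\zeta)_{ij}=\frac{\omega\tau+o(1)}{n}\,\lambda_*^{i-j}e^{\zeta(j-i)/n}\1_{i\le j}.
\]
Rows and columns have norm $O(n^{-1/2})$. Take $u_{ip}=m^{-1/2}\lambda_*^ie_p(i/m)$ for $p\le N$, and $u'=\bar\omega u$. By Riemann sums, $u^*K(\zeta)u'\to(\tau V_\zeta)_N$ and $\|K(\zeta)\|_2\to\tau\|V_\zeta\|_2$. This gives the stated limit.

In case (i), let $v=(\mu^{i-1})_i$ and $v'=(\mu^{m-j})_j$. The entries of $R+\mu^{-m}vv'^\T$ are bounded by $1$, and $n\delta\to0$. Hence $\delta R=-\delta\mu^{-m}vv'^\T+o(1)$. Since $L\to\infty$ and $L=o(n)$,
\[
\|v_0\|^2\sim\frac n{2L},\qquad \|v-v_0\|^2\le C\sum_{i\geq0}e^{-2Li/n}(i/n)^2\le\frac{Cn}{L^3},
\]
and the same holds for $v'$. Moreover $\mu^{-m}=\mu_0^{-m}(e^\zeta+o(1))$ and $|\mu_0|^{-m}\sim e^L$. The relation $\tau_ne^L=2L$ now gives the claim, with $u$ proportional to $v_0$ and $u'$ proportional to $\bar v_0'$. The entries of $u,u'$, and the norms of the rows and columns of $K(\zeta)$, are $O(\sqrt{L/n})$.

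In both cases, if $\lambda_*^2\ne1$, summing a geometric series shows that $u^\T u$ and $u'^\T u'$ tend to $0$.
\end{proof}

\subsection{Reduction of the Toeplitz matrix}

Let $\iota:\C^m\to\C^n$ be the inclusion as the last $m$ coordinates.

\begin{lem}\label{le:red}
There exist an isometry $\phi:\C^d\to\C^n$, a unitary matrix $(\psi,J)$ where $\psi$ has $d$ columns, and an invertible matrix $S(\zeta)$ analytic in $\zeta$, such that
\[
\big\|\delta^{-1}(T_n(\bfa)-\bfa(\mu))S(\zeta)-(0,J)\big\|_1\to0,\qquad \big\|S(\zeta)-(\phi,\iota K(\zeta))\big\|_2\to0 .
\]
The matrices $\phi,\psi,J$ do not depend on $\zeta$. The matrix $\phi$, and the matrix $\psi$ with its rows reversed, converge to isometries $\phi^\infty,\psi^\infty:\C^d\to\ell^2(\N)$ which depend only on $\bfa$ and $\lambda_*$. If $u'$ is spread, then $Ju'-\binom{u'}0\to0$.
\end{lem}

\begin{proof}
Let $\mathbf f=(\lambda-\mu)\bfb_\mu$ and $T'=T_m(\mathbf f)$. By \eqref{eq:factor},
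\[
T_n(\bfa)-\bfa(\mu)=\begin{pmatrix}B&T'\\0_d&B'\end{pmatrix},
\]
where $B$ vanishes outside its first $O(1)$ rows and $B'$ vanishes outside its last $O(1)$ columns.

\emph{Step 1: decay below the diagonal.} Fix $\theta<1$ close to $1$. The symbol $\mathbf f(\theta\,\cdot)$ converges to a symbol with no zero on $\dS^1$ and winding number $0$. Its Toeplitz matrix is $D^{-1}T'D$ with $D=\diag(\theta^i)$. By (F1),
\begin{equation}\label{eq:decay}
|(T'^{-1})_{ij}|\le C\theta^{i-j},
\end{equation}
and each entry with fixed indices converges. Toeplitz matrices and their inverses are symmetric about the antidiagonal, so the entries at a fixed distance from the bottom right corner converge too.

Set $\Phi=T'^{-1}B$ and $\Psi=B'T'^{-1}$. The $i$-th row of $\Phi$ is $O(\theta^i)$ and the $j$-th column of $\Psi$ is $O(\theta^{m-j})$. Hence $\Phi$, and $\Psi$ read from the right, converge in $\ell^2$ to limits depending only on $\bfa$ and $\lambda_*$. Moreover $B'\Phi=O(\theta^m)$, which is $o(\delta)$ by \eqref{eq:model}.

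\emph{Step 2: $\delta T'^{-1}=K(\zeta)+o(1)$.} Let $f_1,\ldots,f_m$ be the canonical basis. We have $R\sN=\mu R+I$. Multiplying by $\sN^\T$ and using $\sN\sN^\T=I-f_mf_m^\T$, we get
\[
R\sN^\T=\mu^{-1}\big(R-\sN^\T-Rf_mf_m^\T\big).
\]
Now $\delta\sqrt n\to0$ and $\delta Rf_m\to0$. Hence $\delta R\sN=\mu\,\delta R+o(1)$ and $\delta R\sN^\T=\mu^{-1}\delta R+o(1)$. The matrix $T_m(\bfb_\mu)$ is a linear combination of boundedly many powers of $\sN$ and of $\sN^\T$. Therefore $\delta R\,T_m(\bfb_\mu)=\bfb_\mu(\mu)\delta R+o(1)$, and (F1) gives
\[
\delta R\,T_m(\bfb_\mu)^{-1}=K(\zeta)+o(1).
\]
Next, $T'=T_m(\bfb_\mu)(\sN-\mu)+bf_1^\T$, where the vector $b$ is bounded and supported on the first $O(1)$ coordinates. Thus
\[
T'^{-1}=(I-T'^{-1}bf_1^\T)\,R\,T_m(\bfb_\mu)^{-1}.
\]
The vector $T'^{-1}b$ is bounded by \eqref{eq:decay}, and $\delta f_1^\T R\to0$. This proves the claim.

\emph{Step 3: normalization.} With $S_1=\begin{pmatrix}I_d&0\\-\Phi&\delta T'^{-1}\end{pmatrix}$ we have
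\[
\delta^{-1}(T_n(\bfa)-\bfa(\mu))S_1=\begin{pmatrix}0&I_m\\-\delta^{-1}B'\Phi&\Psi\end{pmatrix}.
\]
Set $\Gamma=(I+\Phi_0^*\Phi_0)^{-1/2}$, $\Omega=(I+\Psi_0^*\Psi_0)^{-1/2}$, $S=S_1(\Gamma\oplus\Omega)$ and
\[
\phi=\binom{I_d}{-\Phi_0}\Gamma,\qquad J=\binom{I_m}{\Psi_0}\Omega,\qquad \psi=\binom{-\Psi_0^*}{I_d}(I+\Psi_0\Psi_0^*)^{-1/2}.
\]
The first estimate of the lemma follows from Step 1, since the error has rank at most $d$. So does the convergence of $\phi$ and $\psi$. Finally $\Omega=I+\Psi_0^*E\Psi_0$ for a bounded $d\times d$ matrix $E$, and the rows of $\Psi_0$ are bounded in $\ell^1$. By Lemma \ref{le:K}, $K(\zeta)\Psi_0^*\to0$. For spread $u'$ we also have $\Psi_0u'\to0$. Together with Step 2, this gives the two remaining claims.
\end{proof}

\subsection{Proof of Theorem \ref{th:main} (i) and (ii)}

The function
\[
F_n(\zeta)=\det\big((\psi,J)^*\delta^{-1}(M_n-\bfa(\mu))S(\zeta)\big)
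\]
has zero process $\cZ_n-L$ on any fixed disc, for large $n$. Lemmas \ref{le:K} and \ref{le:red} allow us to apply Lemma \ref{le:lip} with $Y=(0,J)$. It shows that $F_n$ is locally bounded in $L^2$. Together with \eqref{eq:finite}, it also shows that $F_n(\zeta)$ is close in $L^2$ to
\begin{equation}\label{eq:approx}
\det\big(0_d\oplus I_N+W^{(n)}(I_d\oplus\kappa(\zeta))\big),\qquad W^{(n)}=(\psi,Ju')^*X_n(\phi,\iota u).
\end{equation}
In case (i), $N=1$, $\kappa(\zeta)=e^\zeta$, and the error tends to $0$ as $n\to\infty$. In case (ii), $\kappa(\zeta)=(\tau V_\zeta)_N$, and the error tends to $0$ as $n\to\infty$ and then $N\to\infty$.

We claim that $W^{(n)}$ converges in law to $W_N$. Its $d\times d$ corner converges in law to $\Xi$. Up to an arbitrarily small error in $L^2$, this corner depends on a bounded number of entries of $X_n$. The other entries of $W^{(n)}$ are linear forms in the $X_{ij}$ whose coefficients tend to $0$ uniformly, so deleting a bounded number of variables does not affect them. Their covariance matrix tends to the identity. The expectation of the product of two of them tends to $0$, because $u$ and $u'$ are spread, and therefore also asymptotically orthogonal to $\phi,\psi$ and to their conjugates. The claim follows from Lindeberg's theorem.

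Hence the finite dimensional laws of $F_n$ converge to those of $\det W_0+e^\zeta\det W_1$ in case (i), and of $\cF(\tau V_\zeta)$ in case (ii). By (F2), it remains to check that these functions are a.s.\ not identically zero.

If $d\ge1$, choose sets $\mathcal I,\mathcal J$ of $d$ rows on which $\psi^\infty$ and $\phi^\infty$ are invertible. Given the other entries, $\det\Xi$ is a non-zero polynomial in the independent atomless variables $(X_{ij})_{i\in\mathcal I,j\in\mathcal J}$. So $\det W_0=\det\Xi\ne0$ a.s. Then $\det W_1\neq0$ a.s., since the last entry of $W_1$ is an independent Gaussian variable. This settles case (i). In case (ii), $\|V_\zeta\|_2\to0$ as $\zeta\to-\infty$, so $\cF(\tau V_\zeta)$ tends to $\cF(0)=\det\Xi\ne0$ in probability. \qed

\section{The Ginibre limit for Gaussian noise}\label{sec:gauss}

Let $G$ denote a matrix with iid standard complex Gaussian entries. The method of this section is that of \cite{MO}. We give the proof because we need errors which depend on $\eta$ alone.

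\begin{prop}\label{prop:gauss}
Let $A=A_n$ be deterministic, with $\eta\to\infty$, $\liminf\beta>0$ and $\ell\le\eta^{1/10}$. The correlation functions of the eigenvalues of $(A+G)/\ell$ converge locally uniformly to those of the Ginibre process. In particular the point processes converge.
\end{prop}

Fix an integer $m\ge1$. Below, $B$ is any compression of $A$ to a subspace of codimension at most $m$, and the points $z,z',z_j$ are $O(\ell)$. All estimates are uniform in these data. Set
\[
\cL_B=\begin{pmatrix}\eta&-B^*\\B&\eta\end{pmatrix},\qquad \cK_B=\cL_B^{-1}=\begin{pmatrix}\eta H_B&H_BB^*\\-BH_B&\eta\tilde H_B\end{pmatrix},\qquad h_B(z)=e^{-\eta^2}\det\cL_{B-z},
\]
where $H_B=H_B(\eta)$. We have $\|\cK_B\|\le1/\eta$ and $\|\cK_A\|_2^2=2$. The Cauchy--Schwarz inequality gives $\alpha\le\beta\le1$ and $|\gamma|^2\le\beta(1-\beta)$, so $\ell\ge1$.

Extended by zero, $\cK_B$ differs from $\cK_A$ by a matrix of rank at most $2m$, hence of trace norm $O(1/\eta)$. The resolvent expansion in $z$ then gives
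\begin{equation}\label{eq:stab}
\|\cK_{B-z}-\cK_A\|_2=O(\ell/\eta),\qquad \eta\Tr H_{B-z}=\eta+b(z)+o(1),\qquad b(z)=2\Re(\gamma z).
\end{equation}
By the definition of $\ell$, the quantities $b(z)$, $\gamma\ell$ and $\alpha\ell^2$ are bounded.

\subsection{Spherical integrals}

Let $N$ be the size of $B$ and $dv$ the uniform probability on the unit sphere of $\C^N$. Set
\[
k_B(z)=\frac1{(N-1)!}\int e^{-\|(B-z)v\|^2}dv ,
\]
and let $\nu_{B,z}$ be the probability measure proportional to $e^{-\|(B-z)v\|^2}dv$. We denote by $B^v$ the compression of $B$ to $v^\perp$.

\begin{lem}\label{le:sphere}
We have $\eta^{-1}h_B(z)k_B(z)=(2\pi\beta)^{-1/2}e^{-b(z)^2/2\beta}+o(1)$. If $v$ has law $\nu_{B,z}$, then $\eta^2\ell^2h_{B^v}(z')/h_B(z')-\beta$ tends to $0$ in every $L^p$.
\end{lem}

\begin{proof}
Let $\xi$ be a centered complex Gaussian vector with covariance $H_{B-z}$. In polar coordinates, one sees that $h_B(z)k_B(z)$ is the density of $\|\xi\|^2$ at $1$, and that $\nu_{B,z}$ is the law of $\xi$ given $\|\xi\|=1$.

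We have $\eta\|\xi\|^2=\sum_ix_iE_i$, where the $E_i$ are iid exponential variables and the $x_i$ are the eigenvalues of $\eta H_{B-z}$. Here $x_i\le1/\eta$, $\sum x_i=\eta+b(z)+o(1)$ and $\sum x_i^2=\beta+o(1)$. If a set $\mathcal I$ of indices satisfies $\sum_{\mathcal I}x_i^2\ge\beta/4$, then by concavity of the logarithm, for large $\eta$,
\[
\prod_{i\in\mathcal I}(1+\theta^2x_i^2)^{-1/2}\le(1+\theta^2/\eta^2)^{-\beta\eta^2/8}\le(1+\beta\theta^2/8)^{-1}.
\]
The left-hand side is the modulus of the characteristic function of $\sum_{\mathcal I}x_iE_i$. So this sum has a bounded density. Taking all indices, the central limit theorem for $\eta\|\xi\|^2$ holds uniformly at the level of densities. This proves the first claim.

Split the indices into three sets as above. Under the conditioning, the joint law of the coordinates of $\xi$ in any two of them has a bounded density with respect to their unconditioned law. Indeed this density is the ratio of the bounded density of the third sum to the density of $\eta\|\xi\|^2$ at $\eta$. We cut a matrix $E$ into nine blocks and use the usual moment bound for Gaussian quadratic forms on each. This gives
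\[
\big\|\langle v,Ev\rangle-\Tr EH_{B-z}\big\|_{L^p}\le C_p\eta^{-2}\|E\|_2 .
\]
By Jacobi's formula for complementary minors, $h_{B^v}(z')/h_B(z')$ is the determinant of the $2\times2$ matrix with entries $\langle v,(\cK_{B-z'})_{ab}v\rangle$. By \eqref{eq:stab}, this matrix multiplied by $\eta$ equals
\[
\begin{pmatrix}\beta&\gamma\\-\bar\gamma&\alpha\end{pmatrix}+O_{L^p}(\ell/\eta).
\]
Since $\alpha\beta+|\gamma|^2=\beta\ell^{-2}$ and $\ell^3/\eta\to0$, the second claim follows.
\end{proof}

\subsection{Moments of characteristic polynomials}

Let $\Delta$ be the Vandermonde determinant, and $\mathcal D_B=\E\prod_{j=1}^m|\det(B+G-z_j)|^2$.

\begin{lem}\label{le:char}
With $z_j=\ell w_j$,
\[
\frac{|\Delta(w)|^2\,\mathcal D_B}{\eta^{m^2}\prod_jh_B(z_j)}=(2\pi)^{m/2}\beta^{-m^2/2}\,e^{\sum_j(b(z_j)^2/2\beta-|w_j|^2)}\det(e^{w_i\bar w_j})+o(1).
\]
\end{lem}

\begin{proof}
Let $Z=\diag(z_j)$ and $\mathcal B=\bigoplus_j(B-z_j)$. Matrices of size $m$ act on the first factor of $\C^m\otimes\C^N$. The duality formula for characteristic polynomials \cite{Gre,MO} reads
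\[
\mathcal D_B=\E\det\begin{pmatrix}Q&-\mathcal B^*\\ \mathcal B&Q^*\end{pmatrix},
\]
where $Q$ is an $m\times m$ standard complex Gaussian matrix. Write $Q=UP$ with $U$ unitary and $P=(\eta^2+\eta S)^{1/2}$. Then $U$ is Haar distributed and $P^2$ is an independent Wishart matrix, so that
\begin{equation}\label{eq:dual}
\frac{\mathcal D_B}{\eta^{m^2}\prod_jh_B(z_j)}=\frac{\pi^{-m(m-1)/2}}{\prod_{j<m}j!}\int dU\int_{S>-\eta}e^{-\eta\Tr S}\,\frac{\Lambda(U,S)}{\Lambda(I,0)}\,dS .
\end{equation}
Here $\Lambda(U,S)$ is the determinant in the duality formula, and $dS=\prod dS_{ii}\prod_{i<j}d^2S_{ij}$.

Multiply the matrix by $\diag(U^*,I)$ on the left and by $\diag(I,U)$ on the right. It becomes $\cL_B+\cV$, where
\[
\cV=\begin{pmatrix}P-\eta&Z'\\-Z&P-\eta\end{pmatrix},\qquad Z'=U^*Z^*U .
\]
For bounded $S$ we have $P-\eta=S/2-S^2/(8\eta)+O(\eta^{-2})$, and
\[
\ln\det(I+\cK_B\cV)=\Tr\cK_B\cV-\tfrac12\Tr(\cK_B\cV)^2+O(\ell^3/\eta).
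\]
The diagonal blocks of $\cK_B$ have trace $\eta+O(1/\eta)$. Up to $O(\eta^{-2})$, the trace of their product is $\alpha$, the trace of $\cK_B^2$ is $4\beta-2$, and the upper and lower off-diagonal blocks of $\cK_B^2$ have traces $2\gamma$ and $-2\bar\gamma$. The terms involving only $Z$, or only $Z'$, do not depend on $(U,S)$ and cancel in the ratio. The integrand in \eqref{eq:dual} is therefore
\[
\exp\Big(-\frac\beta2\Tr S^2+\Tr S(\gamma Z+\bar\gamma Z')+\alpha\Tr(Z'Z-Z^*Z)+o(1)\Big).
\]

We now dominate it. Fischer's inequality for the Gram matrix of the two block columns gives
\[
|\Lambda(U,S)|^2\le\det(Q^*Q+\mathcal B^*\mathcal B)\det(QQ^*+\mathcal B\mathcal B^*).
\]
So the integrand is at most $\exp(\frac12f(S)+\frac12\tilde f(USU^*))$ in modulus, where
\[
f(S)=\ln\det\Big(I+\eta S\bigoplus_jH_{B-z_j}\Big)-\eta\Tr S
\]
and $\tilde f$ is defined with $\tilde H$. These two functions are concave and vanish at $0$. By \eqref{eq:stab}, on bounded sets they equal $-\frac\beta2\Tr S^2+\sum_jb(z_j)S_{jj}+o(1)$. By concavity they are at most $C-\|S\|_2$ on their whole domain.

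We may thus integrate the asymptotic form. The Gaussian integral in $S$ turns \eqref{eq:dual} into
\[
\frac{(2\pi)^{m/2}\beta^{-m^2/2}}{\prod_{j<m}j!}\,e^{\sum_jb(z_j)^2/2\beta}\int e^{\ell^{-2}\Tr(Z'Z-Z^*Z)}dU+o(1).
\]
We conclude with the Harish-Chandra--Itzykson--Zuber formula
\[
|\Delta(w)|^2\int e^{\ell^{-2}\Tr Z'Z}dU=\Big(\prod_{j<m}j!\Big)\det(e^{w_i\bar w_j}).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:gauss}}

Set $B_0=A$. Given $B_{j-1}$, sample $v_j$ from $\nu_{B_{j-1},z_j}$ and set $B_j=B_{j-1}^{v_j}$. The partial Schur decomposition \cite[Section 4]{MO} expresses the $m$-point function of $A+G$ as
\[
\rho_m(z_1,\ldots,z_m)=\pi^{-m}|\Delta(z)|^2\,\E\Big[\mathcal D_{B_m}\prod_{j=1}^mk_{B_{j-1}}(z_j)\Big].
\]
With $z_j=\ell w_j$, a telescoping product rewrites this as
\[
\ell^{2m}\rho_m=\pi^{-m}\,\E\bigg[\frac{|\Delta(w)|^2\mathcal D_{B_m}}{\eta^{m^2}\prod_jh_{B_m}(z_j)}\ \prod_j\frac{h_{B_{j-1}}(z_j)k_{B_{j-1}}(z_j)}{\eta}\ \prod_{i\le j}\frac{\eta^2\ell^2h_{B_j}(z_i)}{h_{B_{j-1}}(z_i)}\bigg].
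\]
We insert Lemmas \ref{le:sphere} and \ref{le:char}. The factors involving $2\pi$, $\beta$ and $b(z_j)$ cancel, and we are left with
\[
\pi^{-m}e^{-\sum_j|w_j|^2}\det(e^{w_i\bar w_j})+o(1).
\]
These limits are bounded by $\pi^{-m}$, so the method of moments gives convergence in law. \qed

\section{Universality}\label{sec:univ}

We prove Theorem \ref{th:univ}. For a matrix $M$, $z\in\C$ and $y>0$, let
\[
\cH=\begin{pmatrix}0&M-z\\(M-z)^*&0\end{pmatrix},\qquad \cG=\cG_M(z,y)=(\cH-\iC y)^{-1},\qquad g=g_M(z,y)=y\Tr H_{M-z}(y).
\]
The diagonal blocks of $\cG$ are $\iC y\tilde H_{M-z}(y)$ and $\iC yH_{M-z}(y)$, and both have trace $\iC g$. With $|\cG|=(\cH^2+y^2)^{-1/2}$, we have $\Im\cG=y|\cG|^2$ and $\|\cG\|_2^2=2g/y$. For two such resolvents, the triangle inequality and operator monotonicity give
\begin{equation}\label{eq:mono}
|\cG|^k\le\Big(1+\frac{\|\cH-\cH'\|+|y-y'|}y\Big)^k|\cG'|^k,\qquad k=1,2 .
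\end{equation}
We write $j'=n+j$. Adding $h$ to the entry $(i,j)$ of $M$ adds $V_h=he_ie_{j'}^*+\bar he_{j'}e_i^*$ to $\cH$, where $(e_a)$ is now the canonical basis of $\C^{2n}$.

We will use the following remark twice.
\begin{enumerate}
\item[$(\ast)$] Let the entries be independent and centered, with variance at most $1$. Suppose that $\xi$ does not depend on the entry $(i,j)$, that $\xi'\ge0$, and that $|\xi|\le\xi'$ whenever this entry has modulus at most $2$. Then $\E|\xi|\le\frac43\E\xi'$, by Chebyshev's inequality.
\end{enumerate}

\subsection{The resolvent on large scales}

The next lemma is a form of the usual self-consistent equation (compare \cite{HKR}) in which the dimension does not appear.

\begin{lem}\label{le:global}
Let $Y$ have independent centered entries with a common variance $s\in[1/2,1]$ and uniformly bounded moments. Let $A$ be any deterministic matrix, $\cG=\cG_{A+Y}(z,y)$ and $\omega=y+s\E g$. There is a constant $C$, depending only on the moment bounds, such that for $y\ge C$ and every deterministic $E$ with $\|E\|\le1$,
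\[
\|\E\cG-\cG_A(z,\omega)\|_1\le\frac{C\omega}{y^2},\qquad \Var(\Tr E\cG)+\sum_a\Var(\cG_{aa})\le\frac{C\omega^2}{y^4}.
\]
\end{lem}

\begin{proof}
Set $\Lambda=1+\|\cG\|_2^2=1+2g/y$ and, for a matrix $F$,
\[
N_{ij}(F)=|F_{ij'}|+|F_{j'i}|+|\cG_{ii}F_{j'j'}|+|\cG_{j'j'}F_{ii}|,\qquad\text{so that}\qquad\sum_{i,j}N_{ij}(F)^2\le C\Lambda\|F\|_2^2 .
\]
Fix $(i,j)$ and suppose that $|Y_{ij}|\le2$. Let $\cG^x$ be the resolvent with $Y_{ij}$ replaced by $x$, and put $h=x-Y_{ij}$ and $\nu=N_{ij}(\cG)$. In this proof, $O(\cdot)$ may hide a fixed power of $1+|x|$.

Brackets denote $2\times2$ submatrices on $\{i,j'\}$. The resolvent identity gives
\[
[\cG^x]=\frac{[\cG]-\det[\cG]\,[V_h]}{D},\qquad D=\det(I+[\cG][V_h]).
\]
As $y\ge1$, we have $\det[\cG]=O(\nu)$, $D=1+O(\nu)$ and $1/D=\det(I-[\cG^x][V_h])=O(1)$. So the off-diagonal entries of $[\cG^x]$ are $O(\nu)$, and its diagonal entries are those of $[\cG]$ multiplied by $1+O(\nu)$.

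From $\cG^x-\cG=-\cG(V_h-V_h\cG^xV_h)\cG$ we deduce $\Tr E(\cG^x-\cG)=O(N_{ij}(\cG E\cG))$. The Efron--Stein inequality and $(\ast)$ yield
\[
\Var(\Tr E\cG)\le C\,\E\,\Lambda\|\cG E\cG\|_2^2 .
\]
Hence $\Var(\Tr E\cG)$ and $\sum_a\Var(\cG_{aa})$ are at most $Cy^{-2}\E\Lambda^2$. With $E=I$ we get $\Var\Lambda\le Cy^{-4}\E\Lambda^2$. For large $y$ it follows that $\E\Lambda^2\le2(\E\Lambda)^2\le C\omega^2/y^2$. This proves the variance bounds.

Next, let $F=\cG E$. From $\cG^xE=F-\cG^xV_hF$ we get
\[
(\cG^xE)_{j'i}=F_{j'i}-\bar h\,\cG_{j'j'}F_{ii}+O(\nu N_{ij}(F)),\qquad \cG^x_{j'j'}(\cG^xE)_{ii}=\cG_{j'j'}F_{ii}+O(\nu N_{ij}(F)).
\]
Let $x$ be an independent copy of $Y_{ij}$. Then $\E_xx=0$ and $\E_xx\bar h=s$, so that
\[
\big|\E_x\big[x(\cG^xE)_{j'i}+s\,\cG^x_{j'j'}(\cG^xE)_{ii}\big]\big|\le CN_{ij}(\cG)N_{ij}(F).
\]
The same holds with $i,j'$ exchanged and the factor $x$ replaced by $\bar x$. We sum over $i,j$, using $(\ast)$ and the Cauchy--Schwarz inequality. With $\mathcal Y=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$, we find
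\[
|\E\Tr E(\mathcal Y+\iC sg)\cG|\le C\,\E\Lambda^2\le C\omega^2/y^2 .
\]
By the variance bounds, $sg$ may be replaced by $s\E g=\omega-y$. It remains to use
\[
\cG-\cG_A(z,\omega)=-\cG_A(z,\omega)\big(\mathcal Y+\iC(\omega-y)\big)\cG\qquad\text{and}\qquad\|\cG_A(z,\omega)\|\le1/\omega .\qedhere
\]
\end{proof}

\subsection{A matrix with a Gaussian component}

From now on $A=A_n$ satisfies the assumptions of Theorem \ref{th:univ}, and $z$ lies in a disc $\mathbb D$ of arbitrary fixed radius $R\ge2$ around $0$. Set $t=\eta^{-1/20}$ and $t'=t/(1-|\varrho|)$. Define iid entries by
\[
Y_{ij}=\frac{\mathsf b_{ij}X_{ij}}{1-t'}+\sqrt{t'\varrho}\,\mathsf n_{ij},\qquad \tilde X=Y+\sqrt t\,G .
\]
Here $\mathsf b_{ij}$ is Bernoulli with mean $(1-t')^3$, $\mathsf n_{ij}$ is a real standard Gaussian variable, and all variables are independent. Then $\E|Y_{ij}|^2=1-t$. The mixed moments of $\tilde X_{ij}$ and $X_{ij}$ agree up to order three, and those of order four differ by $O(t)$. Put $B=A+Y$ and $\tilde M=B+\sqrt t\,G$.

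\begin{lem}\label{le:B}
\begin{enumerate}
\item[\textup{(a)}] Let $M$ be the sum of $A$ and of a noise as in Lemma \ref{le:global}, with $s\in\{1-t,1\}$. Then $\E\|\cG_M(0,\eta)\|_2^4\le C$, and $\E\sum_a|\cG_M(0,y)_{aa}|^2\le C$ for $t\eta\le y\le\eta$.
\item[\textup{(b)}] In probability, $g_B(z,y)/\eta\to1$ uniformly for $z\in\mathbb D$ and $t\eta/4\le y\le4t\eta$. The same holds along any sequence $y\ge t\eta$ with $y=o(\eta)$.
\item[\textup{(c)}] The eigenvalue process of $\tilde M/\ell$ converges to the Ginibre process.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q(\omega)=\Tr H_{A-z}(\omega)$. This function is decreasing. By \eqref{eq:mono} and $\beta\ge c$, we have $q(\eta)=1+O(1/\eta)$ and $-\omega q'(\omega)\ge c$ on $[\eta/2,2\eta]$. So $q$ takes the value $1$ at a point $\eta(z)=\eta+O(1)$.

For $t\eta/4\le y\le\eta$, Lemma \ref{le:global} gives $\E g=\omega q(\omega)+O(\omega/y^2)$, that is
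\begin{equation}\label{eq:self}
1-sq(\omega)-y/\omega=O(y^{-2}).
\end{equation}
This forces $\eta/2\le\omega\le C\eta$, and then $\omega=\eta(z)+O(y)$. The errors $\omega/y^2$ in Lemma \ref{le:global} are therefore $O(\varepsilon_0)$, where $\varepsilon_0=t^{-2}\eta^{-1}\to0$. Claim (a) follows, since $\|\cG_A(0,\omega)\|_2^2\le8$. Claim (b) follows from $\E g=(\omega-y)/s$, and the uniformity comes from \eqref{eq:mono}.

For (c), we check that $B/\sqrt t$ satisfies the hypotheses of Proposition \ref{prop:gauss} in probability. By (b), $\Tr H_{B-z}(y)\sim\eta/y$. This trace is convex in $y^2$, so we may differentiate the asymptotics: $y^2\Tr H_{B-z}(y)^2\sim\eta/(2y)$ on $[t\eta/2,2t\eta]$. The equation $t\Tr H_{B-z}(y)=1$ thus has a solution $\eta_B(z)\sim t\eta$. For $B/\sqrt t$, the parameter $\eta$ is equivalent to $\sqrt t\,\eta$ and the parameter $\beta$ tends to $1/2$.

Write $\ell_B/\sqrt t$ for its parameter $\ell$. It suffices to show that $\ell_B/\ell\to1$. Let $U_M(z,y)=\Tr H_{M-z}(y)(M-z)^*$, the trace of the lower left block of $\cG_M(z,y)$, and set
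\[
u_A(z)=U_A(z,\eta(z)),\qquad u_B(z)=U_B(z,\eta_B(z)).
\]
We have $\partial_{\bar z}U=-y^2\Tr H\tilde H$ and $\partial_{y^2}U=-\Tr H^2(M-z)^*$. Along a level set of $\Tr H$, we have $\partial_{\bar z}y^2=\Tr H^2(M-z)/\Tr H^2$. Hence
\[
\partial_{\bar z}u_A(0)=-\ell^{-2},\qquad\partial_{\bar z}u_B(0)=-\ell_B^{-2}.
\]

Fix $z$ and take $s=1-t$, $y=t\eta(z)$. The left-hand side of \eqref{eq:self} then vanishes at $\omega=\eta(z)$, so $\omega=\eta(z)+O(\varepsilon_0)$. By Lemma \ref{le:global}, in probability,
\[
g_B(z,y)=\eta(z)+O(\varepsilon_0),\qquad U_B(z,y)=u_A(z)+O(\varepsilon_0).
\]
The first relation gives $\eta_B(z)=y+O(t\varepsilon_0)$. For $y\asymp t\eta$, the derivatives of order $k\ge1$ of $U_B$ and $g_B$ in $(z,y)$ are bounded by $C\|\cG\|_2^2\|\cG\|^{k-1}\le C\eta(t\eta)^{-k}$. Consequently $u_B(z)=u_A(z)+O(\varepsilon_0)$ in probability.

The function $\eta_B$ solves $tg_B(z,y)=y$, and $1-t\partial_yg_B\ge c$ at this solution. The same derivative bounds thus give $\nabla^2u_B=O(\varepsilon_0)$ on $\mathbb D$. Likewise $\nabla^2u_A=O(1/\eta)$. Finite differences between the points $0$, $1$ and $\iC$ now show that $\ell_B^{-2}-\ell^{-2}\to0$ in probability. Since $\ell$ is bounded, $\ell_B/\ell\to1$. We conclude by applying Proposition \ref{prop:gauss} conditionally on $Y$.
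\end{proof}

\subsection{The resolvent on small scales}

We set
\[
\epsilon=10^{-3},\qquad y_*=\eta^{-1+\epsilon},\qquad y_0=\eta^{-1-3\epsilon},\qquad y_1=t\eta^{1+2\epsilon}.
\]
Let $\mathcal E$ be the event that $|g_B(z,y)/\eta-1|\le1/10$ for all $z\in\mathbb D$ and $y\in[t\eta/4,4t\eta]\cup\{y_1\}$. It depends only on $Y$, and its probability tends to $1$.

\begin{lem}\label{le:flow}
Condition on $Y\in\mathcal E$. For $z\in\mathbb D$ and $y_*\le y\le t\eta$, there is an event $\Omega$ of probability at least $1-e^{-\eta^{c}}$ on which $g_{\tilde M}(z,y)\le C\eta$, and such that for all vectors $u$ and all $p\ge1$,
\[
\big\|\1_\Omega\langle u,\Im\cG_{\tilde M}(z,y)u\rangle\big\|_{L^p}\le C_p\langle u,\Im\cG_B(0,t\eta)u\rangle .
\]
\end{lem}

\begin{proof}
Choose $\omega\in[t\eta/2,4t\eta]$ with $\omega-tg_B(z,\omega)=y$. Realize $\sqrt t\,G$ as the value at time $t$ of a matrix Brownian motion $(G_s)$. Define
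\[
\cG_s=\cG_{B+G_s}(z,\omega_s),\qquad g_s=g_{B+G_s}(z,\omega_s),\qquad \dot\omega_s=-g_s,\qquad\omega_0=\omega .
\]
The It\^o drift $\iC g_s\cG_s^2$ cancels the term $\iC\dot\omega_s\cG_s^2$, so $\cG_s$ is a local martingale. We stop it at the first time when $\omega_s\le y/2$ or $|g_s-g_0|\ge\eta^{\epsilon/2}/\omega_s$. Before this time $g_s\asymp\eta$.

We have $d\langle g\rangle_s\le C\|\cG_s^2\|_2^2\,ds\le C\omega_s^{-3}|d\omega_s|$, hence $\langle g\rangle_s\le C\omega_s^{-2}$. We apply the exponential martingale inequality at each of the $O(\ln\eta)$ dyadic levels of $\omega_s$. It shows that the second stopping rule is triggered with probability at most $e^{-\eta^c}$. Let $\Omega$ be the complementary event. On $\Omega$,
\[
|\omega_s-(\omega-sg_0)|\le\int_0^s\frac{\eta^{\epsilon/2}}{\omega_{s'}}\,ds'\le C\eta^{-1+\epsilon/2}\ln\eta=o(y).
\]
So the first rule is not triggered either, and $\omega_t\sim y$.

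Finally, $m_s=\langle u,\Im\cG_su\rangle=\omega_s\|\cG_su\|^2$ is a positive local martingale with $d\langle m\rangle_s\le Cm_s^2\omega_s^{-2}ds$. Up to the stopping time, $\int\omega_s^{-2}ds\le C/(\eta y)\le C$. The stopped process therefore has $L^p$ norm at most $C_pm_0$. We conclude with \eqref{eq:mono}, used at both ends of the path.
\end{proof}

Let $\cN$ be a $y_0$-net of $\mathbb D$ with at most $\eta^3$ points, and let $p=3/\epsilon$. For any matrix $M$, define
\[
m_a(z)=|\cG_M(z,y_0)|_{aa},\qquad \bar m_a=\Big(\sum_{z\in\cN}m_a(z)^p\Big)^{1/p},\qquad \Sigma=\sum_{a=1}^{2n}\big(\bar m_a^2+\eta\,\bar m_a^4\big).
\]
Here $|\cG|_{aa}$ is a diagonal entry of the matrix $|\cG|$. By \eqref{eq:mono}, $m_a(z)\le2\bar m_a$ on $\mathbb D$. In terms of the singular values $s_i$ of $M-z$, we also define
\[
\mathsf u(z)=\sum_i\ln s_i,\qquad \mathsf v(z)=\frac12\sum_i\ln(s_i^2+y_0^2),\qquad \Theta(z)=\sum_i\frac{y_0^2}{s_i^2+y_0^2}.
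\]
The functions $\mathsf u\le\mathsf v$ are subharmonic, and $\Delta\mathsf u/2\pi$ is the eigenvalue process of $M$. Moreover
\begin{equation}\label{eq:uv}
\Theta\le2(\mathsf v-\mathsf u),\qquad\text{and}\qquad\mathsf v-\mathsf u\le\Theta\quad\text{if }\Theta\le1/2 .
\end{equation}

\begin{lem}\label{le:apriori}
Let $M=\tilde M$. Then $\dP(\Sigma\le\eta^{11\epsilon})\to1$. In probability, $\int_{\mathbb D}(\mathsf v-\mathsf u)\to0$, and $\Theta(z)\to0$ for each $z\in\mathbb D$.
\end{lem}

\begin{proof}
Let $\Omega$ be the intersection of $\mathcal E$ with the events of Lemma \ref{le:flow} for all $z\in\cN$ and all $y=2^ky_*\le t\eta$. Its probability tends to $1$.

\emph{Step 1: the bound on $\Sigma$.} By the spectral theorem,
\[
m_a(z)\le C\frac{y_*}{y_0}\Big(\sum_{y=2^ky_*\le\eta}|\cG(z,y)_{aa}|+\|\cG(z,\eta)e_a\|\Big).
\]
Consider first the terms with $y>t\eta$ and the last term. By \eqref{eq:mono} they are comparable with their values at $z=0$. These values are at most $1/(t\eta)$, and the sum over $a$ of their squares has bounded expectation by Lemma \ref{le:B}(a). For $y\le t\eta$, Lemma \ref{le:flow} bounds the conditional $L^p$ norm on $\Omega$ by $C|\cG_B(0,t\eta)_{aa}|$, which has the same two properties. Since $|\cN|^{1/p}\le\eta^\epsilon$ and $y_*/y_0=\eta^{4\epsilon}$,
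\[
\E\,\1_\Omega\sum_a\bar m_a^2\le C\eta^{10\epsilon}\ln^2\eta,\qquad \E\,\1_\Omega\sum_a\bar m_a^4\le C\eta^{20\epsilon}(t\eta)^{-2}\ln^4\eta .
\]
The first claim follows from Markov's inequality.

\emph{Step 2: the least singular value.} We condition on $Y\in\mathcal E$. Let $P$ be the spectral projection of $BB^*$ on $[0,y_1^2)$. Since $g_B(0,y_1)\le2\eta$,
\[
\rank P\le Ct\eta^{2+2\epsilon},\qquad \Tr(I-P)\tilde H_B(t\eta)\le Ct^{-1}\eta^{-2\epsilon}.
\]
By Lemma \ref{le:flow} and Minkowski's inequality, for $z\in\cN$ the variable $\1_\Omega\,y_*^2\Tr(I-P)\tilde H_{M-z}(y_*)$ has $L^k$ norm at most $C_k\eta^{-\epsilon}$, for every $k$. A union bound and \eqref{eq:mono} give an event $\Omega'\subset\Omega$, of probability tending to $1$, on which this quantity is at most $1/4$ for all $z\in\mathbb D$.

Let $s_{\min}$ be the least singular value of $M-z$, with left singular vector $\xi$. If $s_{\min}\le y_*$, then $y_*^2\tilde H_{M-z}(y_*)\ge\xi\xi^*/2$. On $\Omega'$ we deduce $\|P\xi\|^2\ge1/2$, and so $\|(M-z)^{-1}P\|\ge1/(2s_{\min})$.

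We now argue as in \cite{SST}. For a unit vector $e$, given $(I-ee^*)M$, the variable $1/\|(M-z)^{-1}e\|$ is the modulus of a complex Gaussian variable of variance $t$. Hence $\dP(\|(M-z)^{-1}e\|\ge x)\le1/(tx^2)$. Let $\xi'$ be an independent standard Gaussian vector. With conditional probability at least $e^{-1}$, we have $\|(M-z)^{-1}P\xi'\|\ge\|(M-z)^{-1}P\|$. Therefore
\[
\dP\big(\|(M-z)^{-1}P\|\ge x\big)\le\frac{C\rank P}{tx^2},\qquad\text{and}\qquad \dP(\Omega',\,s_{\min}\le x)\le C\eta^{2+2\epsilon}x^2\quad\text{for }x\le y_* .
\]

\emph{Step 3: conclusion.} On $\Omega$, we have $\sum_iy_*^2/(s_i^2+y_*^2)=y_*g(z,y_*)\le C\eta^\epsilon$ for all $z\in\mathbb D$. We treat separately the singular values below and above $y_*$, and find
\[
\mathsf v(z)-\mathsf u(z)\le\frac{C\eta^\epsilon y_0}{\min(s_{\min},y_*)}.
\]
By Step 2, $\E\,\1_{\Omega'}(\mathsf v(z)-\mathsf u(z))\le C\eta^{1+2\epsilon}y_0=C\eta^{-\epsilon}$. Together with \eqref{eq:uv}, this proves the last two claims.
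\end{proof}

\subsection{Comparison}

\begin{lem}\label{le:compare}
Let $\mathsf J$ be either $\int f\,\Delta\mathsf v$ for a real $f\in C_c^\infty(\mathbb D)$, or $\Theta(z)$ for some $z\in\mathbb D$. If $\varphi$ is smooth and bounded, with bounded derivatives, then
\[
\E\varphi(\mathsf J(A+X_n))-\E\varphi(\mathsf J(A+\tilde X))\to0 .
\]
\end{lem}

\begin{proof}
Let $\chi$ be smooth, with $\1_{(-\infty,1]}\le\chi\le\1_{(-\infty,2]}$, and let $F=\chi(\eta^{-11\epsilon}\Sigma)\varphi(\mathsf J)$. We show that the expectations of $F$ in the two models differ by $o(1)$. This is enough. Indeed, the case $\varphi=1$ and Lemma \ref{le:apriori} then show that the cutoff tends to $1$ in probability in both models.

\emph{Step 1: derivatives.} Fix $(i,j)$ and set $\vartheta=(\bar m_i\bar m_{j'})^{1/2}$. Let $\partial$ be the derivative with respect to the entry $(i,j)$ in a direction $h\in\dS^1$, and let $V=V_h$. With $y=(y_0^2+x^2)^{1/2}$,
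\[
|\cG(z,y_0)|=\frac2\pi\int_0^\infty\Im\cG(z,y)\,\frac{dx}y,\qquad \partial^k\,\Im\cG=(-1)^kk!\sum_{l=0}^k(\cG^*V)^l(\Im\cG)(V\cG)^{k-l}.
\]
By the Cauchy--Schwarz inequality, each of
\[
|\cG(z,y)_{ab}|\quad(y\ge y_0),\qquad y_0\,|(\cG(z,y_0)^2)_{ab}|,\qquad \frac2\pi\int_0^\infty|(\Im\cG(z,y))_{ab}|\,\frac{dx}y
\]
is at most $(m_a(z)m_b(z))^{1/2}$. In a product, each factor $V$ contributes one index $i$ and one index $j'$. It follows that $|\partial^km_a(z)|\le C_km_a(z)\vartheta^k$. This type of bound is preserved by sums and powers of positive functions, so it holds for $\bar m_a$, $\vartheta$ and $\Sigma$.

Since $\mathsf v=\frac12\ln|\det(\cH-\iC y_0)|$ and $\Theta=\frac{y_0}2\Im\Tr\cG$, the same entry bounds give $|\partial^k\mathsf J|\le C_k\vartheta^k$ for $k\ge1$. Altogether, for every matrix $M$,
\begin{equation}\label{eq:der}
|\partial^kF|\le C_k\vartheta^k,\qquad|\partial(1/\vartheta)|\le C,\qquad|\partial\ln\Sigma|\le C\vartheta .
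\end{equation}

\emph{Step 2: one entry.} Freeze the other entries, and regard $F$, $\vartheta$ and $\Sigma$ as functions of the value $x$ of the noise at $(i,j)$. Let $\mathcal P$ be the Taylor polynomial of degree $3$ of $F$ at $0$. For all $x\in\C$,
\[
|F(x)-\mathcal P(x)|\le C|x|^4\vartheta(0)^4 .
\]
When $|x|\vartheta(0)$ is small, this follows from \eqref{eq:der} and Taylor's formula. Otherwise it follows from the boundedness of $F$ and the bounds on the coefficients of $\mathcal P$.

The polynomial $\mathcal P$ has the same expectation under the two laws. Under either law, the region $|x|>\eta^{1/10}$ contributes at most $C_D\eta^{-D}\vartheta(0)^4$ to the expectation of $F-\mathcal P$, for every $D$.

If $F$ vanishes on the disc $|x|\le\eta^{1/10}$, then $\mathcal P=0$ and there is no other contribution. If not, then $\Sigma\le2\eta^{11\epsilon}$ at some point of this disc, and so $\vartheta\le\eta^{-1/5}$ at that point. By \eqref{eq:der}, $\vartheta$ and $\Sigma$ are then constant on the disc up to factors $1+o(1)$. On the disc, $F-\mathcal P$ is a quartic form with coefficients $O(\vartheta^4)$, plus $O(|x|^5\vartheta^5)$. The fourth moments differ by $O(t)$, and $\vartheta\le t$.

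Finally, by \eqref{eq:mono}, $\vartheta(0)\le(1+2/y_0)\vartheta(x)$ if $|x|\le2$. We have thus shown that, for all $|x|\le2$ and all $D$,
\begin{equation}\label{eq:one}
|\E F(X_{ij})-\E F(\tilde X_{ij})|\le Ct\,\vartheta(x)^4\,\1_{\Sigma(x)\le4\eta^{11\epsilon}}+C_D\eta^{-D}\vartheta(x)^4 .
\end{equation}

\emph{Step 3: all entries.} For $\theta\in[0,1]$, let $\E_\theta$ refer to iid noise whose law is the mixture of the laws of $X_{11}$ and $\tilde X_{11}$ with weights $\theta$ and $1-\theta$. The derivative of $\E_\theta F$ is the sum over $(i,j)$ of the expectations of the differences in \eqref{eq:one}. We have $\sum_{i,j}\vartheta^4\le(\sum_a\bar m_a^2)^2$. By $(\ast)$,
\[
\Big|\frac d{d\theta}\E_\theta F\Big|\le Ct\eta^{22\epsilon}+C_D\eta^{-D}\,\E_\theta\Big(\sum_a\bar m_a^2\Big)^2 .
\]
The first term tends to $0$. By \eqref{eq:mono}, $\bar m_a\le\eta^3\|\cG(0,\eta)e_a\|$. By Lemma \ref{le:B}(a), the last expectation is therefore at most $C\eta^{12}$, and we take $D=13$.
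\end{proof}

\subsection{Proof of Theorem \ref{th:univ}}

Passing to a subsequence, we may assume that $\ell$ converges. Let $\mathcal X$ be the Ginibre process dilated by its limit. By Lemmas \ref{le:B}(c) and \ref{le:apriori}, for the matrix $\tilde M$ the measure $\Delta\mathsf v/2\pi$ converges in law to $\mathcal X$, and $\Theta(z)\to0$ in probability. The radius of $\mathbb D$ being arbitrary, Lemma \ref{le:compare} transfers both facts to $A+X_n$. For this matrix, \eqref{eq:uv} and Fubini's theorem show that $\mathsf v-\mathsf u\to0$ locally in measure, in probability.

It remains to upgrade this to convergence in $L^1_{\mathrm{loc}}$. We use the following deterministic fact. Let $\mathsf u_n\le\mathsf v_n$ be subharmonic on a disc, with $\Delta\mathsf v_n$ of bounded mass and $\mathsf v_n-\mathsf u_n\to0$ in measure. Then $\mathsf v_n-\mathsf u_n\to0$ in $L^1_{\mathrm{loc}}$.

To see this, subtract the same harmonic function from both, so that $\mathsf v_n$ becomes the logarithmic potential of its Riesz measure. Then $(\mathsf v_n)$ is bounded above and relatively compact in $L^1$. The sequence $(\mathsf u_n)$ is bounded above too, and none of its subsequences tends to $-\infty$ locally uniformly. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor}, it is relatively compact in $L^1_{\mathrm{loc}}$. The fact follows.

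The mass of $\Delta\mathsf v$ on any disc is tight. Hence $\int f\,(\Delta\mathsf v-\Delta\mathsf u)\to0$ in probability for every $f\in C_c^\infty(\C)$, and the eigenvalue process $\Delta\mathsf u/2\pi$ converges to $\mathcal X$. \qed

\section{Strong noise and the critical process}\label{sec:strong}

\subsection{Proof of Theorem \ref{th:main} (iii)}

Let $\delta=\sigma_n/\sqrt n$ and
\[
z_n=\bfa\big(\lambda_*e^{-x\tau_n^2/2n}\big),\qquad A=\delta^{-1}(T_n(\bfa)-z_n),
\]
so that $M_n=z_n+\delta(A+X_n)$. Note that $\tau_n^2/n\to0$. We compute the parameters \eqref{eq:param}.

As in \cite{BCC}, $T_n(\bfa)$ differs from the circulant matrix with symbol $\bfa$ by a matrix of bounded rank. For $y\asymp\tau_n$, such a change modifies $\cG_A(0,y)$ by $O(1/\tau_n)$ in trace norm. It therefore modifies each of the four traces below by $O(\tau_n^{-2})$, and we may compute them with the circulant matrix.

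The matrix $A$ is then normal. Its eigenvalues are $\delta^{-1}(\bfa(\lambda_*e^{\iC\theta})-z_n)$, where $\theta\in(-\pi,\pi]$ runs over a translate of $2\pi\mathbb Z/n$. Put $\theta=u\tau_n^2/2n$, so that $u$ runs over a grid of mesh $4\pi/\tau_n^2$. For bounded $u$ the eigenvalue equals
\[
\frac{\tau_n}2\big(\omega(x+\iC u)+o(1)\big),
\]
with a constant $\omega\in\dS^1$. For all $u$ its modulus is at least $\tau_n(c|u|-C)$, because $\lambda_*$ is regular.

Take $y=v\tau_n/2$ and write $\kappa=(x^2+v^2)^{1/2}$. By dominated convergence, locally uniformly in $v>0$,
\[
\Tr H_A(y)\to\frac1\pi\int\frac{du}{u^2+\kappa^2}=\frac1\kappa ,
\]
and similarly
\[
y^2\Tr H_A(y)^2\to\frac{v^2}{2\kappa^3},\qquad y^2\Tr H_A(y)\tilde H_A(y)\to\frac{v^2}{2\kappa^3},\qquad y\,|\Tr H_A(y)^2A^*|\to\frac{v|x|}{2\kappa^3}.
\]
So $\eta$ exists and corresponds to $\kappa\to1$. We obtain
\[
\eta\sim\frac{\tau_n}2\sqrt{1-x^2},\qquad\beta\to\frac{1-x^2}2,\qquad\ell^{-2}\to\frac{1-x^2}2+\frac{x^2}2=\frac12 .
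\]
By Theorem \ref{th:univ}, the eigenvalues of $(M_n-z_n)/(\sqrt2\delta)$ converge to the Ginibre process. If $\zeta=x\tau_n^2/2+\sqrt2\tau_nw$, then
\[
\bfa(\lambda_*e^{-\zeta/n})=z_n-\sqrt2\delta\,(\omega w+o(1))
\]
locally uniformly in $w$. The Ginibre process is invariant under rotations, and the claim follows. \qed

\subsection{Proof of Theorem \ref{th:crit}}

If $d=0$ the process $\cZ(\tau)$ does not depend on the law of $X_{11}$. We may therefore assume in all cases that the noise is standard complex Gaussian.

(a) We have $V_{\zeta+\iC s}=U^*V_\zeta U$, where $U$ is the multiplication by $e^{\iC sx}$. By \eqref{eq:finite} and the unitary invariance of Gaussian matrices, the families $(\cF(K))_K$ and $(\cF(U^*KU))_K$ have the same law when $K$ runs over finite rank operators. By continuity, this extends to Hilbert--Schmidt operators.

(b) and (c) Let $\tau^{(j)}$ tend to $0$ or to $\infty$, and fix a metric for the convergence in law of point processes. Take $\sigma_n=|\bfa'(\lambda_*)|\tau^{(j)}/\sqrt n$. By Theorem \ref{th:main}(ii), if $n=n_j$ is large enough, then $\cZ_{n_j}$ and $\cZ(\tau^{(j)})$, both normalized as in the statement, are within distance $1/j$. We take $n_j$ increasing so fast that \eqref{eq:model} holds along $(n_j)$. It remains to apply Theorem \ref{th:main}(i) or (iii) along this sequence.

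(d) Let $K_\zeta$ be the rank one operator with kernel $Le^{-L\zeta x}e^{-L\zeta(1-y)}$. Locally uniformly on $\{\Re\zeta>0\}$, its norm is bounded and
\[
\tau V_{L\zeta}=c\,K_\zeta+E,\qquad c=\frac{\tau e^{L\zeta}}L,\qquad\|E\|_2=O(L^{-1/2}).
\]
A determinant is affine along rank one directions, and this property passes to $\cF$. Since $|c|\to\infty$, Lemma \ref{le:lip} gives, in $L^2$,
\[
c^{-1}\cF(\tau V_{L\zeta})=\cF(E+K_\zeta)-\cF(E)+c^{-1}\cF(E)=\cF(K_\zeta)-\cF(0)+o(1).
\]
By \eqref{eq:finite}, $\cF(K_\zeta)-\cF(0)$ is the determinant of $\Xi$ bordered by independent Gaussian analytic functions. Those in the last row and column have kernel
\[
\int_0^1Le^{-L(\zeta+\bar\zeta')x}dx\to\frac1{\zeta+\bar\zeta'},
\]
except for the corner entry, whose kernel is the square of this one. The limiting determinant is a.s.\ not identically zero because $\det\Xi\ne0$. We conclude by (F2). \qed

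\end{document}
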